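\documentclass[11pt, oneside]{amsart}
\usepackage{geometry}
\usepackage{amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HFhat}{\widehat{HF}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\Isharp}{I^{\#}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\uC}{\underline{C}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\Sp}{\mathrm{Sp}}
\numberwithin{equation}{section}

\title[Framed instanton homology is not Heegaard Floer homology]{Framed instanton homology is not\\ Heegaard Floer homology}
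\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Kronheimer and Mrowka conjectured that instanton and Heegaard Floer homology agree over the complex numbers. We disprove this conjecture by showing that there is a closed three-manifold whose framed instanton homology and Heegaard Floer hat homology have different dimensions. The difference comes from the triple cup product. We prove that its action on framed instanton homology satisfies a universal relation, and we construct a three-manifold whose Heegaard Floer homology violates that relation.
\end{abstract}
\maketitle

%-------------------------------------------------------------------
\section{Introduction}
Heegaard Floer homology, monopole Floer homology and embedded contact homology are three constructions of a single invariant. Instanton Floer homology, which is built from representations of the fundamental group, has long been expected to be a fourth. Kronheimer and Mrowka made this precise by conjecturing that the instanton and Heegaard Floer homologies of every balanced sutured manifold are isomorphic over $\C$ \cite[Conjecture 7.24]{KM}. For the complement of a ball in a closed three-manifold $Y$, their conjecture reads
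\begin{equation}\label{eq:conj}
\Isharp(Y;\C)\cong \HFhat(Y;\C).
\end{equation}

There is a good deal of evidence for \eqref{eq:conj}. Lidman, Pinz\'on-Caicedo and Scaduto proved it for integral surgeries on knots which are L-space knots in both theories \cite{LPS}. It was then verified for many more surgeries by Baldwin--Sivek \cite{BS-conc}, for almost-rational plumbings by Alfieri--Baldwin--Dai--Sivek \cite{ABDS}, and for most Seifert fibered spaces of nonzero orbifold degree by Li--Ye \cite{LY-surgery}. In general, the two sutured theories have the same graded Euler characteristic \cite{LY-euler}, and the dimension of instanton homology is at most the number of generators in any admissible Heegaard diagram \cite{BLY}.

Our main result is that the conjecture is false. Throughout, closed three-manifolds are connected and oriented, Floer homology has coefficients in $\C$, and the signs in Heegaard Floer homology are the canonical ones \cite{AM}.

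\begin{theorem}\label{main}
There is a closed three-manifold $Y$ with $\dim \Isharp(Y)\neq\dim\HFhat(Y)$. More precisely, there is a closed three-manifold $Z$ with $b_1(Z)=9$ and a null-homologous knot $K\subset Z$ such that
\begin{align*}
\dim \Isharp(Z_{11}(K))&=\dim \Isharp(Z_{10}(K))+\dim \Isharp(Z),\\
\dim \HFhat(Z_{11}(K))&<\dim \HFhat(Z_{10}(K))+\dim \HFhat(Z).
\end{align*}
\end{theorem}

Thus \eqref{eq:conj} fails for at least one of $Z$, $Z_{10}(K)$ and $Z_{11}(K)$. We do not determine which.

The two theories are separated by their structure as modules over $\Lambda^*H_1(Y;\C)$. On the instanton side the action is written $\mu$, and there is a decomposition $\Isharp(Y)=\bigoplus_s \Isharp(Y;s)$ into generalized eigenspaces for the action of $H_2(Y)$. The index $s\in H^2(Y;\Q)$ plays the role of the first Chern class of a spin$^c$ structure. Let $\Omega_Y\in\Lambda^3H_1(Y;\Q)$ be the triple cup product form on $H^1(Y;\Q)$.

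\begin{theorem}\label{relation}
For every closed three-manifold $Y$, the relation
\[
\mu(\Omega_Y)=\pm\tfrac{32}{3}\,\mu(\PD(s))
\]
holds on $\Isharp(Y;s)$, with a universal sign. In particular, if $b_1(Y)=3$ and $\Omega_Y\neq0$, then $\Lambda^3H_1(Y)$ acts by zero on $\Isharp(Y)$.
\end{theorem}

Heegaard Floer homology obeys no such constraint.

\begin{theorem}\label{example}
There is a closed three-manifold $Y$ with $b_1(Y)=3$ and $\Omega_Y\neq 0$ such that $\Lambda^3H_1(Y)$ acts nontrivially on $\HFhat(Y)$.
\end{theorem}

Here is a sketch of the proofs. Let $\bu$ be the universal characteristic class which defines $\mu$. From Mu\~noz's relations \cite{Munoz} we deduce that $\int_\Sigma a(\bu)$ is a scalar for each surface $\Sigma$, where $a$ is a certain elliptic integral. We show that this relation persists in one-parameter families of surfaces. Sweeping out $Y$ by such a family gives $\int_Ya(\bu)=0$. The index theorem gives $\int_Y\bu=0$, and Theorem \ref{relation} comes from comparing the two. The function $a$ is a period of the Seiberg--Witten curve \cite{SW}. The theorem was suggested by the physical description of Donaldson theory \cite{MW, MM, Matone}, in which the prepotential has a nonzero cubic term, but no physical argument is used in the proof.

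For Theorem \ref{example} we show that subquotients of a Heegaard Floer complex cut out by linear inequalities are again Heegaard Floer complexes, and we use this to realize the cochain complex of a three-torus. Finally, a band sum of Whitehead doubles turns the difference in module structures into a difference in the rank of one map in a surgery exact triangle. The argument says nothing about manifolds with vanishing triple cup product, such as rational homology spheres.

\subsection*{Organization}
Section \ref{sec:background} collects the facts we need about both theories. Theorem \ref{relation} is proved in Section \ref{sec:relation}. In Section \ref{sec:main} we deduce Theorem \ref{main} from Theorems \ref{relation} and \ref{example}. The manifold of Theorem \ref{example} is constructed in Section \ref{sec:example}, which is independent of Sections \ref{sec:relation} and \ref{sec:main}.

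%-------------------------------------------------------------------
\section{Background on Floer Homology}\label{sec:background}

\subsection{Instanton homology}
Let $(Y,\omega)$ be an admissible pair, so that the $1$-cycle $\omega$ has odd intersection with some closed oriented surface. Let $I(Y)_\omega$ be its relatively $\Z/8$-graded instanton homology \cite{Donaldson, KM}, and let $\bu$ be $-\frac14p_1$ of the universal $SO(3)$-bundle. The slant products $\mu(c)=\bu/c$, for $c\in H_*(Y)$, act on $I(Y)_\omega$ and commute in the graded sense. By the K\"unneth formula we regard $\bu$ as a cohomology class on $Y$ whose coefficients are these operators. Then $\int_cf(\bu)$ is an operator for each polynomial $f$. The classes $\mu(c)$ may also be inserted in the map induced by a cobordism $W$, and the result depends only on the class of $c$ in $H_*(W)$.

\begin{lemma}\label{muY}
The operator $\mu([Y])$ on $I(Y)_\omega$ is zero.
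\end{lemma}
\begin{proof}
This operator counts trajectories of index one, each weighted by its relative characteristic number $-\frac14p_1$. By the index formula, a trajectory from $b$ to $b'$ has weight $\frac18(1+h(b')-h(b))$, for some function $h$ on the critical points. So the operator is $\pm\frac18(\partial+h\partial-\partial h)$, which sends cycles to boundaries.
\end{proof}

For a connected surface $R\subset Y$ of genus $g\geq1$ with $\omega\cdot R$ odd, $I(Y|R)_\omega$ is the generalized $(2g-2,2)$-eigenspace of $(\mu(R),\mu(\mathrm{pt}))$. For a $1$-cycle $\lambda$ in any closed $Y$, the framed instanton homology is $\Isharp(Y,\lambda)=I(Y\#T^3|T^2)_{\lambda+S^1}$, and $\Isharp(Y)=\Isharp(Y,0)$. The point class acts on it as the scalar $2$. Excision \cite[Theorem 7.7]{KM}, as spelled out in \cite[Section 3.1]{LPS}, gives an isomorphism
\begin{equation}\label{eq:excision}
\Isharp(Y)\cong I\big(Y\#(R\times S^1)\,|\,R\big)_{S^1+\eta},
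\end{equation}
where $R$ has genus two and $\eta\subset R$ is a non-separating curve. It commutes with the actions of $H_1(Y)$ and $H_2(Y)$. We also use the following.

\begin{enumerate}
\item[(I1)] If $\Sigma\subset Y$ is a connected surface of genus $h\geq1$, the eigenvalues of $\mu(\Sigma)$ on $I(Y|R)_\omega$, and hence on $\Isharp(Y,\lambda)$, are even integers of absolute value at most $2h-2$ \cite[Proposition 7.5]{KM}.
\item[(I2)] For a framed knot $K\subset Y$ there is an exact triangle of cobordism maps
\[
\cdots\to\Isharp(Y,\lambda)\to\Isharp(Y_n(K),\lambda)\to\Isharp(Y_{n+1}(K),\lambda+K^*)\to\cdots,
\]
where $K^*$ is the dual knot. The bundle defining the first map is trivial over the $2$-handle \cite{Scaduto}.
\item[(I3)] There is a K\"unneth isomorphism $\Isharp(Y\#Y')\cong\Isharp(Y)\otimes\Isharp(Y')$, compatible with cobordism maps and with the action of $H_1$. The group $\Isharp(S^1\times S^2)$ is free of rank one over $\Lambda^*H_1$ \cite[Section 7]{Scaduto}.
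\item[(I4)] Let $c\in H_2(W)$, and let $E$ be the exceptional class of $W\#\overline{\mathbb{CP}}{}^2$. The map on $\Isharp$ induced by the blow-up, with $e^{t\mu(c-E)}$ inserted, is the map induced by $W$, with $e^{t\mu(c)}$ inserted, multiplied by $e^{-t^2/2}\cosh t$ or by $\pm e^{-t^2/2}\sinh t$, according as the bundle is even or odd on $E$. This is the blow-up formula \cite{FS} at $\mu(\mathrm{pt})=2$; compare \cite{BS-Lspace}.
\end{enumerate}

\subsection{Mu\~noz's relations}
Let $\Sigma$ be a closed surface of genus $g$, let $H=H_1(\Sigma;\C)$, and let $\psi_1,\dots,\psi_{2g}$ be the $\mu$-classes of a symplectic basis. Put
\[
u=\mu(\mathrm{pt}),\qquad \alpha=2\mu(\Sigma),\qquad \beta=-4u,\qquad \gamma=-2\textstyle\sum_i\psi_i\psi_{i+g}.
\]
Expanding $f(\bu)$ about $u$ gives
\begin{equation}\label{eq:expand}
\int_\Sigma f(\bu)=\tfrac12\big(\alpha f'(u)+\gamma f''(u)\big).
\end{equation}
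Define $J_r=(\zeta_r,\zeta_{r+1},\zeta_{r+2})\subset\C[\alpha,\beta,\gamma]$, where $\zeta_0=1$ and
\begin{equation}\label{eq:recursion}
\zeta_{r+1}=\alpha\zeta_r+r^2\big(\beta+(-1)^r8\big)\zeta_{r-1}+2r(r-1)\gamma\zeta_{r-2}.
\end{equation}

\begin{theorem}[Mu\~noz \cite{Munoz}]\label{munoz}
The $\Z/4$-graded instanton homology of $(\Sigma\times S^1,S^1)$ is generated under the $\mu$-classes by the relative invariant of $\Sigma\times D^2$. It is isomorphic to
\[
\bigoplus_{j}\Lambda^j_0H\otimes\C[\alpha,\beta,\gamma]/J_{g-j},
\]
where $\Lambda^j_0H$ is the primitive part of $\Lambda^jH$. The eigenvalues of $(\alpha,\beta,\gamma)$ on $\C[\alpha,\beta,\gamma]/J_r$ are $(4k,-8,0)$ for odd $k$ and $(4ki,8,0)$ for even $k$, with $|k|<r$. Moreover, $\gamma f\in J_{r+1}$ if and only if $f\in J_r$.
\end{theorem}

The $\Z/8$-graded group $V_g=I(\Sigma\times S^1)_{S^1}$ is the sum of this module and a second copy, on which each class of degree $d$ is rescaled by $e^{\pi id/4}$ \cite[Section 7]{KM}. The two copies have disjoint spectra. For odd $k$, the eigenvalue $\alpha=4k$ occurs only in the first.

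By gluing, a relation in $V_g$ holds in $I(Y)_\omega$ for every surface of genus $g$ in $Y\times\R$ on which $\omega$ is odd. For instance, $H_1(R)$ acts by zero on $I(Y|R)_\omega$, and every curve on a torus which meets $\omega$ an odd number of times acts by zero on $I(Y)_\omega$.

\subsection{Heegaard Floer homology with signs}\label{sec:signs}
The canonical orientations of Abouzaid and Manolescu \cite{AM} come from the Lie group Pin structures on the Heegaard tori. They determine the complex of a closed or sutured diagram up to isomorphism, and they orient the moduli spaces of polygons compatibly with gluing. Since they are defined by the framings of the curves, they are compatible with disjoint unions, and with local diffeomorphisms of Heegaard surfaces that match the curves. Any other coherent orientation differs from the canonical one by a homomorphism from the periodic domains to $\{\pm1\}$.

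We use the K\"unneth and large surgery theorems for knots \cite[Theorems 7.1 and 4.4]{OS-knots} and the surface decomposition theorem \cite{Juhasz-dec, Ni}, each of which respects the action of $H_1$. These are proved over $\Z$ by Heegaard moves, triangle maps and identifications of the kind just mentioned, so they hold for the canonical orientations.

The exact triangle of \cite{AM} has the same form as (I2):
\begin{equation}\label{eq:HFtriangle}
\cdots\to\HFhat(Y)\to\HFhat(Y_n(K))\to\HFhat(Y_{n+1}(K),K^*)\to\cdots.
\end{equation}
The third term is twisted by the sign character dual to $K^*$, which has no effect if $K^*$ is null-homologous mod $2$. We call the first map the \emph{surgery map}. The three maps intertwine the actions of classes in $H_1$ that are homologous in the cobordism. By associativity, the surgery maps of disjoint knots commute up to sign.

%-------------------------------------------------------------------
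\section{The Triple Cup Product in Instanton Homology}\label{sec:relation}

\subsection{A relation for surfaces}
Define a holomorphic function $a$ near $u=2$ by
\[
a(2)=0,\qquad a'(u)=\frac{4}{2\pi i}\oint_{|z|=1}\frac{dz}{y},\qquad y^2=(z^2+4u)^2-64,
\]
using the branch of $y$ for which $a'(2)=1$. Shrinking the contour onto the segment between the two zeros of $y$ near the origin gives
$a'(2+x)=\frac1{2\pi}\int_0^{2\pi}(1+\frac x4\sin^2\varphi)^{-1/2}d\varphi$. Therefore
\begin{equation}\label{eq:taylor}
a(2+x)=x-\frac{x^2}{32}+\frac{3x^3}{1024}+\cdots.
\end{equation}
Since $\partial_u(y^{-1})=2z^{-1}\partial_z(y^{-1})$, integration by parts gives
\begin{equation}\label{eq:a2}
a''(u)=\frac{8}{2\pi i}\oint_{|z|=1}\frac{dz}{z^2y}.
\end{equation}
Wherever $\bu-2$ is nilpotent, $a(\bu)$ is defined by the series \eqref{eq:taylor}.

\begin{lemma}\label{period}
Let $k$ be odd. On the generalized $2k$-eigenspace of $\mu(\Sigma)$ in $V_g$ we have $\int_\Sigma a(\bu)=2k$.
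\end{lemma}
\begin{proof}
It suffices to work in the local factor $A$ of $\C[\alpha,\beta,\gamma]/J_g$ at $(4k,-8,0)$. There $\zeta_r=0$ for $r\geq g$, so the even and odd parts $E$ and $O$ of $\sum_r\zeta_rt^r/r!$ are polynomials in $t$. Put
\[
p=1-(\beta+8)t^2,\qquad q=1-(\beta-8)t^2,\qquad w=\alpha+2\gamma t^2 .
\]
The recursion \eqref{eq:recursion} says that
\[
pO'+\tfrac12p'O=wE,\qquad qE'+\tfrac12q'E=wO.
\]
Modulo the maximal ideal, $p=1$ and $q=1+16t^2$. So both have holomorphic $A$-valued square roots near the circle $|t|=1$. The functions $G_\pm=\sqrt q\,E\pm\sqrt p\,O$ satisfy
\[
G_\pm'=\pm\frac{w}{\sqrt{pq}}\,G_\pm.
\]
Their product $qE^2-pO^2$ is therefore a constant polynomial, equal to $1$. Thus $G_+$ is invertible and single-valued, so $\exp\oint w\,dt/\sqrt{pq}=1$. As $A$ is local and finite-dimensional, $\frac1{2\pi i}\oint w\,dt/\sqrt{pq}$ is an integer.

Now substitute $t=1/z$, so that $pq=t^4y^2$. By \eqref{eq:a2}, and for a suitable choice of square roots, this integer is
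\[
\frac1{2\pi i}\oint_{|z|=1}\frac{(\alpha+2\gamma z^{-2})\,dz}{y}=\tfrac14\big(\alpha a'(u)+\gamma a''(u)\big).
\]
Reduction modulo the maximal ideal shows that it equals $k$. The lemma follows from \eqref{eq:expand}.
\end{proof}

\subsection{Loops of surfaces}
Put $\kappa_j=\int_\Sigma\bu^j$. We will show that polynomial relations among the $\kappa_j$ may be differentiated along loops of surfaces. The proof uses parametrized moduli spaces, as in \cite{Ruberman}, so we first explain how to insert these classes in families.

For a surface $\Sigma$ in a cobordism $W$, the monomial $\kappa_{j_1}\cdots\kappa_{j_r}$ is the slant product of $\bu^{\times n}$, where $n=\sum j_i$, with the cycle $\Sigma^r\to W^n$ given by diagonal maps. More generally, consider a chain in $W^n$ that has been perturbed to be transverse to all diagonals. One counts pairs, consisting of an instanton and a point of the chain, that satisfy a codimension four condition dual to $\bu$ at each of the $n$ points of $W$. Our cobordisms have admissible ends, so there are no reducibles. The universal bundle therefore extends over the Uhlenbeck compactification away from the bubble points, and the conditions can be made transverse to every stratum. Each bubble lowers the dimension by four: if it absorbs $i$ of the points, then $4i$ conditions are lost, but $4i$ are imposed by requiring these points to lie at the bubble. So bubbling does not occur in cut-down spaces of dimension at most one, and the usual boundary and gluing formulas hold \cite{Donaldson}.

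The same count applies to a family of cobordisms, using chains in its $n$-fold fiber product. The invariant of a cycle depends only on its homology class. For products of cycles it is the usual insertion of $\mu$-classes.

\begin{proposition}\label{loops}
Let $g\geq4$, and let $\rho$ be a polynomial in $\kappa_1,\kappa_2,\dots$ that acts by zero on $V_g$. Let $\Sigma_t\subset Y\times\R$ be a loop of embedded oriented surfaces of genus $g$, constant on a disk, on which $\omega$ is odd. Suppose that its total space $\mathbb S\subset S^1\times Y\times\R$ has trivial normal bundle. Then
\begin{equation}\label{eq:descent}
\sum_j\frac{\partial\rho}{\partial\kappa_j}\int_{\mathbb S}\bu^j=0\qquad\text{on } I(Y)_\omega.
\end{equation}
\end{proposition}
\begin{proof}
Let $\Gamma$ be the mapping class group of $\Sigma$ relative to a disk. It acts on $\Sigma\times D^2$, preserving the bundle dual to a normal fiber over this disk. Its action on $V_g$ is the evident action of $\Sp_{2g}(\Z)$. Let $r$ be the Floer cycle obtained by inserting $\rho$ in $\Sigma\times D^2$. By hypothesis $r=\partial c$ for some chain $c$. For $\phi\in\Gamma$, a path between the auxiliary data and its pullback by $\phi$ gives a chain map $\phi_\#$ and a chain $K_\phi$ with $\partial K_\phi=\phi_\#r-r$. Define
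\[
x_g(\phi)=[K_\phi-\phi_\#c+c]\in V_g.
\]
Two-parameter families show that this is independent of the path, and that $x_g(\phi\phi')=x_g(\phi)+\phi\, x_g(\phi')$. We claim that the cocycle $x_g$ is a coboundary.

Since $H^1(\Sp_{2g}(\Z);V_g)=0$ \cite{Raghunathan}, it suffices to show that $x_g$ vanishes on the Torelli group. There it is an equivariant homomorphism, independent of $c$. By Johnson's theorem \cite{Johnson}, it is the composite of the Johnson homomorphism with an equivariant linear map
\[
\ell:\Lambda^3H=\Lambda^3_0H\oplus(H\wedge\vartheta_g)\to V_g,
\]
where $\vartheta_g\in\Lambda^2H$ is the symplectic class.

Let $\phi$ push the disk around a loop in the class $h\in H_1(\Sigma;\Z)$. Its Johnson invariant is $\pm h\wedge\vartheta_g$. The mapping torus of $\phi^2$ is a trivial $\Sigma$-bundle, in which the section is homologous mod $2$ to a constant one. The classes $\kappa_j$ make no reference to the section, so the family defining $x_g(\phi^2)$ is isomorphic to a constant family. Hence $x_g(\phi)=0$, and $\ell$ vanishes on $H\wedge\vartheta_g$.

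For the other summand, we work in one of the two halves of $V_g$. By Theorem \ref{munoz} and Schur's lemma, $\ell(v)=fv$ on $\Lambda_0^3H$ for some $f\in\C[\alpha,\beta,\gamma]/J_{g-3}$. Let $\Sigma'$ have genus $g-1$, and embed $\Sigma$ in $\Sigma'\times D^2$ by adding a trivial handle inside the fixed disk. The complement of $\Sigma$ induces a map $\iota:V_g\to V_{g-1}$, which sets the two new classes $\psi_i$ equal to zero. For a mapping class $\phi$ of $\Sigma'$, the mapping tori of $\Sigma$ and $\Sigma'$ are fiberwise homologous in that of $\Sigma'\times D^2$, so they define the same classes $\kappa_j$. It follows that $\rho$ acts by zero on $V_{g-1}$, and that $\iota x_g(\phi)=x_{g-1}(\phi)$ for $\phi$ in the Torelli group of $\Sigma'$.

Take $\phi$ to push the disk around a nonzero class $h\in H_1(\Sigma';\Z)$. Then $x_{g-1}(\phi)=0$ as above. In genus $g$, the Johnson invariant of $\phi$ is $\pm h\wedge\vartheta_{g-1}$, whose primitive part is, up to sign,
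\[
v=h\wedge\vartheta_{g-1}-\tfrac{g-2}{g-1}\,h\wedge\vartheta_g.
\]
Thus $0=\iota(fv)=\frac1{g-1}f\cdot h\wedge\vartheta_{g-1}$ in $V_{g-1}$. By Theorem \ref{munoz} this means that $\gamma f\in J_{g-2}$, so $f\in J_{g-3}$. Hence $\ell=0$, which proves the claim.

We return to the loop $\Sigma_t$. The restriction of $\PD(\omega)$ to $\mathbb S$ differs from the dual of the constant section by a class in $H^1(S^1;H^1(\Sigma;\Z/2))$. This class dies in a finite cover of the circle, and traversing the loop $m$ times only multiplies \eqref{eq:descent} by $m$. So we may assume that a neighborhood of $\mathbb S$, with its bundle, is the mapping torus of some $\phi\in\Gamma$ acting on $\Sigma\times D^2$.

Insert $\rho$, defined using $\Sigma_t$, in the constant family of product cobordisms over $S^1$. Computing by the K\"unneth formula, the resulting operator is the left side of \eqref{eq:descent}, up to sign. We may instead stretch the neck along $\Sigma_t\times S^1$. The complement of $\Sigma_0$ gives a chain map $e$ from the Floer complex of $\Sigma\times S^1$ to the endomorphisms of the Floer complex of $Y$. The family of complements gives a homotopy $K'$ between $e\phi_\#$ and $e$. By gluing, our operator is $e(K_\phi)-K'(r)$, which is homologous to $e(x_g(\phi))$ because $r=\partial c$. This vanishes, since $x_g(\phi)\in(\phi-1)V_g$ and $e$ is $\phi$-invariant on homology.
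\end{proof}

\subsection{The relation for three-manifolds}
\begin{proof}[Proof of Theorem \ref{relation}]
Put $Y'=Y\#(R\times S^1)$ and $\omega=S^1+\eta$, as in \eqref{eq:excision}. We work on a joint generalized eigenspace for $H_2(Y')$ in $I(Y'|R)_\omega$, with eigenvalue $s\in H^2(Y';\Q)$. Thus $s(R)=2$, and $s$ takes even values by (I1). Write
\[
\bu=2+\bx_1+\bx_2+\bx_3,
\]
where $\bx_i$ has degree $i$ on $Y'$. We have $\bx_3=0$ by Lemma \ref{muY}.

For $c\in H_2(Y';\Z)$, represent $[R]+2c$ by a connected surface $\Sigma\subset Y'\times\R$. Both $\omega\cdot\Sigma$ and $s(\Sigma)/2$ are odd, so Lemma \ref{period} gives $\int_\Sigma a(\bu)=s(\Sigma)$. These classes span $H_2(Y';\Q)$. Therefore, by \eqref{eq:taylor},
\begin{equation}\label{eq:deg2}
\bx_2-\tfrac1{32}\bx_1^2=s.
\end{equation}

Next, choose an open book on $Y'$ with connected binding $B$ and pages $P_t$ of positive genus. Round the corners of the surfaces
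\[
(P_t\times\{0\})\cup(B\times[0,1])\cup(-P_0\times\{1\})\subset Y'\times\R,
\]
and join $P_0\times\{1\}$ to $R\times\{2\}$ by a fixed tube. This gives a loop of surfaces of genus $g\geq4$ in the class $[R]$, whose total space $\mathbb S$ maps to $Y'$ with degree $\pm1$. The torus swept out by $B$ separates $\mathbb S$, and the normal bundle is trivial on both sides. Its Euler class thus lies in the image of $H^1(B\times S^1)\to H^2(\mathbb S)$. This image is generated by a class of degree one on the fiber, and $[R]^2=0$, so the normal bundle is trivial.

Choose a polynomial $\chi$ that equals $1$ to high order at $2$, and vanishes to high order at the other eigenvalues of $\mu(\Sigma)$ on $V_g$. Replace $a$ by a Taylor polynomial of high order. By Lemma \ref{period},
\[
\rho=\chi(\kappa_1)\Big(\int_\Sigma a(\bu)-2\Big)
\]
is a polynomial in the $\kappa_j$ that acts by zero on $V_g$. On our eigenspace $\chi(\kappa_1)=1$ and $\chi'(\kappa_1)=0$. So Proposition \ref{loops} gives $\int_{Y'}a(\bu)=0$, that is,
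\begin{equation}\label{eq:deg3}
-\tfrac1{16}\bx_1\bx_2+\tfrac3{1024}\bx_1^3=0.
\end{equation}
Substituting \eqref{eq:deg2} in \eqref{eq:deg3} yields
\[
\bx_1^3=64\,\bx_1s.
\]
Now $\int_{Y'}\bx_1^3=\pm6\mu(\Omega_{Y'})$ and $\int_{Y'}\bx_1s=\pm\mu(\PD(s))$. The group $H_1(R)$ acts by zero. So does the $S^1$ factor, since it lies on a torus that meets $\omega$ once. Only the terms coming from $H_1(Y)$ remain, and this proves the relation.

Suppose finally that $b_1(Y)=3$ and $\Omega_Y\neq0$, so that $\Omega_Y$ spans $\Lambda^3H_1(Y;\Q)$. It acts by zero on $\Isharp(Y;0)$. For $0\neq s\in H^2(Y;\Q)$, write $\Omega_Y=\PD(s)\wedge\xi$ with $\xi\in\Lambda^2H_1(Y;\Q)$. On $\Isharp(Y;s)$ we get $\mu(\Omega_Y)=\pm\frac3{32}\mu(\Omega_Y\wedge\xi)=0$.
\end{proof}

%-------------------------------------------------------------------
\section{Proof of Theorem \ref{main}}\label{sec:main}
The exact triangle expresses the rank of a single $2$-handle map in terms of dimensions. We begin with a construction that trades several $2$-handles for one.

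\begin{definition}\label{KL}
Let $L=L_1\cup\dots\cup L_g$ be a framed link in a closed three-manifold $Z$, with $g\geq2$. For each $i$, take a thin annulus with core $L_i$ whose framing is one more than that of $L_i$, and plumb it with a small Hopf band of framing $-1$. Join these $g$ punctured tori by $g-1$ bands to form a surface $\Sigma$ of genus $g$. Set $K(L)=\partial\Sigma$.
\end{definition}

In the next two propositions, $K=K(L)$ and $n=2g-2$. The dual knot in $Z_{n+1}(K)$ has odd order, so the third terms of (I2) and \eqref{eq:HFtriangle} are untwisted. The first proposition is modeled on arguments of Baldwin and Sivek \cite{BS-Lspace}.

\begin{proposition}\label{Ivanish}
If the trace $W_L$ of surgery on $L$ induces the zero map on $\Isharp(Z)$, then
\[
\dim\Isharp(Z_{n+1}(K))=\dim\Isharp(Z_n(K))+\dim\Isharp(Z).
\]
\end{proposition}
\begin{proof}
Let $X_m:Z\to Z_m(K)$ be the trace of $m$-surgery, and let $\Sigma_m\subset X_m$ be the capped-off Seifert surface. We regard $\Sigma_0$ as lying in $Z_0(K)$, and call the generalized $\pm n$-eigenspaces of $\mu(\Sigma_0)$ \emph{extremal}. Give $X_0$ any bundle that is trivial on $Z$.

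Push $L$ off $\Sigma$, and perform the surgeries on its components one at a time, starting from $Z_0(K)$. In each of the triangles (I2), the third manifold is obtained by surgery on $L_i$ with the surface framing. There $\Sigma_0$ compresses to a surface of genus $g-1$, so by (I1) there are no extremal eigenspaces. Hence the trace of $L$, starting from $Z_0(K)$, is an isomorphism on extremal eigenspaces. Its composite with $X_0$ is zero, because the handles can be attached in the other order. We conclude that the map induced by $X_0$ has no extremal component.

Attaching $2$-handles to $X_0$ along $n$ meridians of $K$ with framing $-1$ produces $X_n\#n\overline{\mathbb{CP}}{}^2$, in which $[\Sigma_0]=[\Sigma_n]-\sum E_i$. Let
\[
f(t)=e^{-nt^2/2}\,\Isharp\big(X_n;e^{t\mu(\Sigma_n)}\big).
\]
Insert $e^{t\mu(\Sigma_0)}$ in the blow-up, using a bundle that is odd on exactly $j$ of the $E_i$. By (I4) the result is $\pm f(t)\cosh^{n-j}t\,\sinh^jt$. On the other hand, the insertion can be made in $Z_0(K)$. By the previous paragraph, the result is then a finite sum of terms $t^ie^{kt}$ with $|k|<n$.

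Taking linear combinations over $j$, we see that both $f(t)e^{nt}$ and $f(t)e^{-nt}$ are such sums. All exponents of $f$ are thus both negative and positive, so $f=0$. In particular $\Isharp(X_n)=0$, and (I2) gives the result.
\end{proof}

\begin{proposition}\label{HFnonvanish}
If $[L_1]\wedge\dots\wedge[L_g]$ acts nontrivially on $\HFhat(Z)$, then
\[
\dim\HFhat(Z_{n+1}(K))<\dim\HFhat(Z_n(K))+\dim\HFhat(Z).
\]
\end{proposition}
\begin{proof}
Let $L_i'$ be a pushoff of $L_i$, disjoint from $\Sigma$, using the framing that is two more than the given one. Give $L'_i$ this same framing. We may assume that the bands of Definition \ref{KL} miss the annuli between $L_i$ and $L_i'$. Let $Z'$ be the result of surgery on all the $L_i'$, and let $F=F_g\cdots F_1:\HFhat(Z)\to\HFhat(Z')$ be the composite of the surgery maps.

We claim that $F\neq0$. By \eqref{eq:HFtriangle}, the kernel of $F_1$ is the image of a cobordism in which $L_1'$ bounds a disk. So $[L_1']$ annihilates this kernel. Therefore $[L_1']\cdots[L'_g]\,v\neq0$ implies $[L_2']\cdots[L'_g]\,F_1v\neq0$, and the claim follows by induction.

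In $Z'$ the knots $L_i$ bound disjoint disks, and the annuli of Definition \ref{KL} have framing $-1$ relative to these disks. Thus $K$ lies in a ball in $Z'$, where it is the connected sum $K_0$ of $g$ right-handed trefoils. Since $\nu(K_0)=g$, the rank formula \cite[Proposition 9.6]{OS-rational} gives
\[
\dim\HFhat(S^3_n(K_0))=\dim\HFhat(S^3_{n+1}(K_0))+1.
\]
By the K\"unneth formula and exactness, the surgery map $\HFhat(Z')\to\HFhat(Z'_n(K))$ is injective. Its composite with $F$ is therefore nonzero. This composite factors through the surgery map $\HFhat(Z)\to\HFhat(Z_n(K))$, so that map is nonzero too, and \eqref{eq:HFtriangle} gives the result.
\end{proof}

Next we need an auxiliary manifold. Let $U_1\cup U_2$ be the Whitehead link for which $+1$-surgery on $U_2$ turns $U_1$ into the right-handed trefoil $T$. Let $N$ be the result of $0$-surgery on both components, and let $m,\theta\subset N$ be meridians of $U_1$ and $U_2$. Attaching a $0$-framed $2$-handle along $m$ gives a cobordism $W_m:N\to S^1\times S^2$, and $\theta$ generates $H_1(S^1\times S^2)$.

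\begin{lemma}\label{nil}
The class $[m]$ acts nontrivially on $\HFhat(N)$. The image of $\Isharp(W_m)$ is contained in $\mu(\theta)\Isharp(S^1\times S^2)$.
\end{lemma}
\begin{proof}
By duality, the first statement does not depend on the orientation of $N$. With one orientation, $N$ is $+1$-surgery on the genus one Borromean knot in $\#^2S^1\times S^2$. The knot Floer complex has ranks $1,2,1$ and no differential \cite[Section 9]{OS-knots}. So $\hat v_0:\HFhat(N)\cong H_*(\hat A_0)\to\HFhat(\#^2S^1\times S^2)$ has rank three. Its image is a submodule, hence is the maximal ideal of $\Lambda^*\C^2$, on which every nonzero class in $H_1$ acts nontrivially.

For the second statement, follow $W_m$ by a $(-1)$-framed $2$-handle along $\theta$. This handle induces a surjection $\Isharp(S^1\times S^2)\to\Isharp(S^3)$ whose kernel is the image of $\mu(\theta)$. So it suffices to show that the composite is zero. Attaching the two handles in the other order, we see that it factors through the $2$-handle map $\Isharp(S^3_0(T))\to\Isharp(S^3)$. This map vanishes by exactness, because $\dim\Isharp(S^3_{-1}(T))=3$ and $\dim\Isharp(S^3_0(T))=2$ \cite[Theorem 1.1]{LPS}.
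\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Y$ be the manifold of Theorem \ref{example}, and let $\delta_1,\delta_2,\delta_3$ be integral classes forming a basis of $H_1(Y;\Q)$. Put $Z=Y\#N\#N\#N$, so that $b_1(Z)=9$. Let $m_j$ and $\theta_j$ be the copies of $m$ and $\theta$ in the three summands $N$. Let $L$ consist of the three $0$-framed knots $m_j$, together with three knots $\ell_j$ in the classes $\delta_j+[\theta_j]$, framed arbitrarily. Take $K=K(L)$. Then $g=6$ and $n=10$, and it remains to check the hypotheses of the two propositions.

To compute $\Isharp(W_L)$, attach the handles along the $m_j$ first. By Lemma \ref{nil} and (I3), they map $\Isharp(Z)$ into
\[
\mu(\theta_1)\mu(\theta_2)\mu(\theta_3)\,\Isharp\big(Y\#^3(S^1\times S^2)\big).
\]
In the trace of the $\ell_j$, the class $[\theta_j]$ equals $-\delta_j$. On this subspace, that trace therefore has the same image as it has on the image of $\mu(\delta_1)\mu(\delta_2)\mu(\delta_3)$. The latter operator is zero by Theorem \ref{relation}. Hence $\Isharp(W_L)=0$.

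On the Heegaard side, choose $v\in\HFhat(Y)$ with $\delta_1\delta_2\delta_3v\neq0$, and $v'\in\HFhat(N)$ with $[m]v'\neq0$. The eight vectors $\prod_{j\in J}\delta_j\cdot v$, for $J\subset\{1,2,3\}$, are linearly independent. Apply $\prod_j[m_j](\delta_j+[\theta_j])$ to $v\otimes v'\otimes v'\otimes v'\in\HFhat(Z)$. The coefficient of $\delta_1\delta_2\delta_3v$ in the result is $\pm([m]v')^{\otimes3}\neq0$. So the product of the components of $L$ acts nontrivially.
\end{proof}

%-------------------------------------------------------------------
\section{An Example}\label{sec:example}
In this section we prove Theorem \ref{example}. We first construct a sutured manifold with the required properties, and then close it up.

A \emph{diagram} $\cH=(F,\boldsymbol\alpha,\boldsymbol\beta)$ will be an admissible balanced sutured Heegaard diagram \cite{Juhasz}, with a chosen base generator. Domains vanish on the regions that meet $\partial F$. The group $\Pi$ of periodic domains is $H_2$ of the sutured manifold, and so carries the triple intersection form. Let $\cS$ be the set of domains from an arbitrary generator to the base generator. It is a basis for the totally twisted complex $\uC(\cH)$ in the spin$^c$ structure of the base generator, and $\Pi$ acts on it by translation. The coefficient of $D'$ in $\partial D$ counts holomorphic disks with domain $D-D'$. Thus the multiplicity $n_r$ in each region $r$ defines a filtration. For an order-convex subset $\cT\subset\cS$, we write $\uC(\cT)$ for the subquotient complex that it spans.

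To \emph{close up} a properly embedded arc in $F$ is to attach a band at its two ends and run the arc over the band. If the result is used as an $\alpha$- or $\beta$-curve, then it does not appear in the boundary of any periodic domain, and the underlying three-manifold changes by a cancelling pair of handles.

\subsection{Realizing subquotients}
The following is a version of the large surgery theorem \cite[Section 4]{OS-knots} for vertical tangles. The complements of such tangles also play a central role in \cite{BLY}.

\begin{proposition}\label{realize}
Let $A_1,\dots,A_k$ be linear combinations of the $n_r$ with non-negative integer coefficients. Suppose that every $P\in\Pi$ with $A_i(P)\leq0$ for all $i$ lies in $\Pi'=\Pi\cap\bigcap_i\ker A_i$. Let $\cT\subset\cS$ be either the set where all $A_i\leq0$ or the set where all $A_i\geq0$. Then there is a diagram $\cH'$ such that:
\begin{enumerate}
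\item its group of periodic domains is $\Pi'$, with the same triple intersection form;
\item the basis of $\uC(\cH')$ is identified with $\cT$, and each $n_r$ is the multiplicity in some region of $\cH'$;
\item there is a $\Pi'$-equivariant isomorphism $\uC(\cH')\cong\uC(\cT)$ that respects all the filtrations $n_r$.
\end{enumerate}
\end{proposition}
\begin{proof}
Mark a point in each region. All the modifications below avoid these points.

\emph{Step 1: we may assume that $A_i=n_{p_i}$ for points $p_i\in F$.} It suffices to realize a sum $n_p+n_q$. Drag $p$ towards $\partial F$ along a path that misses $\boldsymbol\beta$, pushing the $\alpha$-curves ahead of it. Choose a path from $\partial F$ to $q$ that misses the new $\alpha$-curves, and join the two paths by a new band. Continue to drag $p$ across the band and along the second path. The moving point crosses no $\alpha$-curve, and it crosses exactly the $\beta$-curves on the second path. So the multiplicity at its final position is $n_p+n_q$.

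All the new intersection points lie beyond the band. If a generator uses $j$ of them, then its difference class with the base generator meets the cocore of the band $\pm j$ times algebraically, whereas each $\alpha$- and $\beta$-curve meets it zero times. So our spin$^c$ structure acquires no new generators. The continuation map is an equivariant homotopy equivalence, filtered by the multiplicities at the marked points. These multiplicities distinguish the elements of $\cS$, so the map is an isomorphism.

\emph{Step 2: the new diagram.} Remove a small disk around each $p_i$. Join the hole to $\partial F$ by an arc $a_i$ that misses $\boldsymbol\alpha$, and by an arc $b_i$ that misses $\boldsymbol\beta$, keeping arcs of the same type disjoint. Wind $b_i$ around the hole, so that in the winding region it meets $a_i$ in points $e_{i,0},\dots,e_{i,w-1}$, numbered outwards. Close up the $a_i$ and $b_i$, and add them to $\boldsymbol\alpha$ and $\boldsymbol\beta$ respectively. Add the points $e_{i,0}$ to the base generator. The result is $\cH'$. It describes the complement of the vertical arcs through the $p_i$, and its periodic domains are those of $\cH$ that vanish at the $p_i$. So it is admissible, and (1) holds.

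A domain from a generator $\bx\cup\{e_{i,j_i}\}$ to the base generator is the same thing as a domain $D\in\cS$ starting at $\bx$ with $A_i(D)=\mp j_i$. The sign depends on the direction of winding, and we choose this direction so that these domains make up $\cT$.

We claim that there are no other generators in this spin$^c$ structure when $w$ is large. For an arbitrary generator, let $j_i$ be the index of its point in the $i$th winding region, or $w$ if it has no such point. Its difference class with the base generator is $\pm\sum_ij_i[\mu_i]$, where $\mu_i$ encircles the $i$th hole, plus an element of a finite set that does not depend on $w$. The relations among the $[\mu_i]$ are $\sum_iA_i(P)[\mu_i]=0$ for $P\in\Pi$. So if the difference class vanishes, the non-negative vector $(j_i)$ is within bounded distance of the subspace spanned by the vectors $(A_i(P))$. By hypothesis, this rational subspace meets the non-negative orthant only at the origin. Hence the $j_i$ are bounded independently of $w$. This proves the claim, and (2).

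\emph{Step 3: the isomorphism.} Place $\mu_i$ between the hole and the winding region, and let $\cH''$ be the result of replacing each $b_i$ by $\mu_i$. Slide the $\beta$-curves that cross $a_i$ over $\mu_i$, and destabilize. This gives a filtered equivariant isomorphism $\uC(\cH'')\cong\uC(\cH)$.

The curves $b_i$ and $\mu_i$ meet once. Counting triangles gives an equivariant filtered chain map, which goes from $\uC(\cH')$ to $\uC(\cH'')$ in the case $A_i\leq0$, and in the opposite direction in the case $A_i\geq0$. Its leading term counts triangles that miss the marked points. For each element of $\cT$ there is exactly one. It is the product of the usual small triangles with the immersed triangles in the winding regions whose vertices are $e_{i,j_i}$, $b_i\cap\mu_i$ and $a_i\cap\mu_i$. In the first case, the map is thus an isomorphism onto the subcomplex $\uC(\cT)$. In the second case it induces an isomorphism from the quotient complex $\uC(\cT)$.
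\end{proof}

\subsection{Three commuting loops}
Suppose we are given periodic domains $P_1,P_2,P_3$, positive integers $d_j$, and sequences of domains $(D^j_k)_{k\in\Z}$ such that
\begin{equation}\label{eq:zigzag}
D^j_0=0,\qquad D^j_{k+d_j}=D^j_k+P_j,\qquad D^j_k\leq D^j_{k+1}\ \text{ or }\ D^j_k\geq D^j_{k+1}.
\end{equation}
Give $\R^3$ its standard cubical cell structure, and assign to each vertex $(k_1,k_2,k_3)$ the sum $D^1_{k_1}+D^2_{k_2}+D^3_{k_3}$. Among the sums at the vertices of a cell $\sigma$ there is a least one, $l_\sigma$, and a greatest one, $h_\sigma$.

\begin{proposition}\label{waves}
There is a diagram $\cH$ with such data for which:
\begin{enumerate}
\item the $P_j$ lie in $2\Pi$, and their triple intersection number is nonzero;
\item the sum assigned to each vertex lies in $\cS$;
\item for each cell $\sigma$ and each $x\in\cS$ with $l_\sigma\leq x<h_\sigma$, the complex $\uC(\{y:x\leq y\leq h_\sigma\})$ is acyclic.
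\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: a flat diagram.} Start with a pointed genus three diagram for $T^3$ in which $\alpha_j$ is homologous to $\beta_j$. Let $P_j$ be the periodic domain with boundary $\alpha_j-\beta_j$. Make the diagram nice, and hence admissible, by the Sarkar--Wang algorithm \cite{SaWa}. This can be done by isotopies alone. Indeed, the algorithm uses a handleslide only when a finger runs along a whole side of a $\beta$-curve without meeting the basepoint region. As in \cite{Plamenevskaya}, this cannot happen once both sides of each $\beta$-curve have been made to touch that region. Remove a disk around the basepoint.

The Euler measure of a periodic domain is an integer, so its total multiplicity over the bigon regions is even. Since $H_1(T^3)$ is torsion-free, the same holds for periodic domains mod $2$. Hence there is a double cover of the surface which is branched at one point in each bigon and is trivial over each curve. Pass to this cover, and replace the $P_j$ by their preimages. The diagram is still admissible, and the triple intersection number becomes $\pm2$. Every region away from the boundary is now a square, and every curve belongs to exactly one $\partial P_j$.

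Let $X$ be the union of these squares. Give a neighborhood of $X$ a flat metric in which they are unit squares, with the $\alpha$-curves horizontal and the $\beta$-curves vertical. Cut each square into small square \emph{tiles} of side $\epsilon$. Let $X^+$ be the union of $X$ with a much smaller square, called a \emph{station}, centered at each vertex of the tiling. A \emph{leaf} is a maximal horizontal or vertical line in $X^+$. Apart from the original curves, every leaf is an arc, since a closed leaf would run around an annulus of squares, contradicting admissibility.

\emph{Step 2: the loops.} For each $j$ we place some \emph{tokens} in the stations. First put one token on each curve of $\partial P_j$. Next write $P_j=\sum_i\pm T_i$ as a signed sum of tiles. For each $i$, choose a rectangle $T_i'\subset T_i$ with a corner in each of the four stations of $T_i$, and put tokens at two opposite corners. We make all choices generically, so that no two tokens lie on the same leaf, even for different $j$.

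Shrink the surface to a thin neighborhood of $X^+$. Extend to the boundary each arc leaf that carries a token, and close it up. Use the horizontal ones as new $\alpha$-curves and the vertical ones as new $\beta$-curves. The result is $\cH$, and the tokens form its base generator. The periodic domains and their triple intersections have not changed.

A \emph{swap} moves two tokens from opposite corners of a rectangle $Q\subset X^+$ to the other two corners. The rectangle may contain further tokens. The domain of the swap is $\pm Q$, according to which diagonal is occupied at first. We will write $P_j$ as the domain of a sequence of swaps of diameter less than $2\epsilon$, involving only the tokens placed for $j$. Let $D$ be $P_j$ minus the domains of the swaps made so far. It is a domain from the current generator to the base generator, and we must reduce it to zero.

First swap across each $T_i'$, having chosen the occupied diagonal to match the sign of $T_i$. Now $D$ is supported near the edges of the tiling. The horizontal part of $\partial D$ consists of one path on each horizontal leaf, starting at its token. A path on a new leaf passes along at most one edge of the tiling. Since $D$ vanishes at a small distance to either side of an edge, equally many passages along that edge go in each direction.

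If a path on an original curve passes along some edge, consider its first passage. If there is no such path, consider any passage. In either case there is a passage along the same edge in the opposite direction, by a path on a new leaf. The tokens of these two paths lie in the stations at the two ends of the edge. Swap them across the thin rectangle between the two passages, which lies in $X^+$. This removes both passages, and it changes the vertical paths only inside stations. Repeat until no horizontal passages remain, and then remove the vertical passages in the same way.

Now $D$ is supported in the stations. In each station, the current and initial tokens differ by a permutation on a planar grid. We undo this permutation by swaps, after which $D=0$.

Read backwards and extended periodically, the successive values of $D$ give a sequence as in \eqref{eq:zigzag}. Doubling $d_j$ and $P_j$ gives (1). The three sequences move disjoint sets of tokens along disjoint sets of leaves, which gives (2).

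\emph{Step 3: acyclicity.} The domain $h_\sigma-l_\sigma$ is a sum of at most three small rectangles. If $\epsilon$ is small, their union embeds in the plane, preserving the horizontal and vertical directions, in such a way that the tokens of $h_\sigma$ in this union lie in distinct rows and columns. The interval $\{y:x\leq y\leq h_\sigma\}$ is then an interval of generators of a planar grid, ordered by positive domains. In other words, it is an interval of positive length in the Bruhat order of a symmetric group; compare \cite{Sarkar}. The positive domains of index one are the empty rectangles. These are the covering relations, and each has coefficient $\pm1$.

Such a Bruhat interval is the face poset of a regular cell decomposition of a ball, with the empty face included \cite[Section 2.7]{BB}. The incidence numbers of a regular cell complex are determined by $\partial^2=0$, up to changing the signs of cells. So our complex is the augmented cellular chain complex of a ball, and is acyclic.
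\end{proof}

\subsection{The construction}
The complexes $E_\sigma$ below are versions of Manolescu and Sarkar's complex of positive domains \cite{MS}.

\begin{proof}[Proof of Theorem \ref{example}]
Let $\cH=(F,\boldsymbol\alpha,\boldsymbol\beta)$ be given by Proposition \ref{waves}. Let $\cH^*$ be one of the diagrams $(-F,\boldsymbol\alpha,\boldsymbol\beta)$ and $(F,\boldsymbol\beta,\boldsymbol\alpha)$, to be chosen later. In both cases $\uC(\cH^*)$ is the dual of $\uC(\cH)$, with basis the domains $-x$ for $x\in\cS$. This identification is equivariant up to a sign character of $\Pi$, so it is equivariant for $2\Pi$.

For $j=1,2,3$, let $\mathcal C_j$ be the diagram on an annulus in which two copies of the core meet in $2d_j$ points and cut off a cycle of $2d_j$ bigons. Its twisted complex is the compactly supported cellular cochain complex of $\R$, on which a generating periodic domain acts as translation by $d_j$. Take the vertex $0$ as base generator.

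Consider the disjoint union $\mathcal C_1\sqcup\mathcal C_2\sqcup\mathcal C_3\sqcup\cH^*\sqcup\cH$. Its twisted complex has a basis of triples $(\sigma,x,y)$, where $\sigma$ is a cell of $\R^3$ and $x,y\in\cS$. The differential enlarges $\sigma$, raises $x$, or lowers $y$. For each region $r$ of $\cH$, consider the functions
\[
A_r=n_r(y-h_\sigma),\qquad B_r=n_r(l_\sigma-x),\qquad C_r=n_r(y-x).
\]
They vanish on the base generator. Enlarging $\sigma$ across a bigon of $\mathcal C_j$ raises $n_r(h_\sigma)$ and lowers $n_r(l_\sigma)$ by non-negative amounts, which by \eqref{eq:zigzag} depend only on the bigon. So all these functions are non-negative integer combinations of multiplicities.

A periodic domain is a triple $(k,P',P'')\in\Z^3\times\Pi\times\Pi$, acting on $\sigma$, $x$ and $y$ respectively. Put $P(k)=\sum k_jP_j$. On this periodic domain, $A_r=n_r(P''-P(k))$ and $B_r=n_r(P(k)-P')$. If all of these are non-positive, then $P'=P''=P(k)$ by admissibility, and all the $A_r$, $B_r$ and $C_r$ vanish. We may therefore apply Proposition \ref{realize} twice, first to impose $A_r\leq0$ and $B_r\leq0$, and then to impose $C_r\geq0$. We obtain a diagram for a sutured manifold $M$, with
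\[
H_2(M)=\{(k,P(k),P(k))\}\cong\Z^3,
\]
whose twisted complex is spanned by the triples satisfying
\[
l_\sigma\leq x\leq y\leq h_\sigma .
\]

The evaluation pairing between $\uC(\cH^*)$ and $\uC(\cH)$ defines an equivariant chain map
\[
(\sigma,x,y)\longmapsto\begin{cases}\pm\sigma& x=y,\\0&x\neq y\end{cases}
\]
from this complex to the compactly supported cochain complex of $\R^3$. We claim that it is a quasi-isomorphism. Filtering by $\dim\sigma$, it suffices to check this on the complex $E_\sigma$ of triples with $\sigma$ fixed. Filter $E_\sigma$ by $x$. By Proposition \ref{waves}(3), all the graded pieces are acyclic, except for the one spanned by the cycle $(\sigma,h_\sigma,h_\sigma)$. This cycle maps to $\pm\sigma$, which proves the claim.

Both complexes are finite free complexes over $\C[\Z^3]$, so they are equivariantly homotopy equivalent. The untwisted complex is the specialization at the trivial character, and the action of $H_1(M)$ is the derivative of the differential at that character. Hence $SFH(M)$ has a summand isomorphic to $H^*(T^3)$, with $H_1(M)$ acting through $\mathrm{Hom}(H_2(M),\Z)=H^1(T^3)$ by cup product.

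We now choose $\cH^*$. The annuli contribute nothing to the triple intersection form on $H_2(M)$, and $\cH$ contributes a nonzero amount. The two choices for $\cH^*$ describe the same oriented three-manifold. But their Heegaard surfaces are oppositely oriented, so a given multiplicity function represents opposite homology classes in the two. Their contributions to the triple intersection form therefore have opposite signs. Choose $\cH^*$ so that the total is nonzero.

It remains to close up $M$. Add product $1$-handles so that $M$, its boundary and its suture are connected. Glue $R_+$ to $R_-$ by a diffeomorphism. The result is the exterior of a knot $J$ in a closed manifold $Y_0$, with a Seifert surface of some genus $g$ along which it decomposes to $M$. Graphs of integral symplectic maps are Zariski dense in the Lagrangian Grassmannian of $H_1(\partial M;\Q)$. So we can choose the gluing to have graph transverse to the kernel of $H_1(\partial M;\Q)\to H_1(M;\Q)$. Then $H_2(Y_0;\Q)=H_2(M;\Q)$ by the Mayer--Vietoris sequence. Thus $b_1(Y_0)=3$ and $\Omega_{Y_0}\neq0$. By \cite{Juhasz-dec, Ni}, $\Lambda^3H_1(Y_0)$ acts nontrivially on $\HFK(Y_0,J,g)\cong SFH(M)$.

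Let $Y$ be a large integral surgery on the connected sum of $J$ with the figure-eight knot. It has the same second homology and triple intersection form as $Y_0$. The complex $CFK^\infty$ of the figure-eight knot has a square summand $\square$, which has top Alexander grading $1$ and whose vertical complex is acyclic. By the K\"unneth theorem, $C=CFK^\infty(J)\otimes\square$ is a summand of the knot complex of the connected sum. By the large surgery theorem, the homologies of
\[
A^+=C\{\max(i,j-g)\geq0\}\qquad\text{and}\qquad\hat A=C\{\max(i,j-g)=0\}
\]
are summands of $HF^+(Y)$ and $\HFhat(Y)$. The quotient $C\{i\geq0\}$ of $A^+$ is acyclic, so
\[
H_*(A^+)\cong H_*(C\{i<0,\ j\geq g\})\cong H_*(C\{i=-1,\ j=g\})\cong\HFK(Y_0,J,g).
\]
The variable $U$ acts by zero on this group, so $H_*(\hat A)\to H_*(A^+)$ is surjective. All of these maps respect the action of $H_1$. Therefore $\Lambda^3H_1(Y)$ acts nontrivially on $\HFhat(Y)$.
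\end{proof}

Theorems \ref{relation} and \ref{example} suggest how the conjecture might be repaired.

\begin{question}
Is there a spectral sequence from $\HFhat(Y)$ to $\Isharp(Y)$ whose first differential, in the torsion spin$^c$ structures, is the action of $\Omega_Y$? This would imply that $\dim\Isharp(Y)<\dim\HFhat(Y)$ for the manifold of Theorem \ref{example} itself.
\end{question}

\end{document}
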